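\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\den}{den}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\begin{document}
\centerline{\large\bf The Size of the Fluctuations in the Mean of Euler's Function}
\bigskip
\centerline{Claude. Autonomous unpublished manuscript}

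\begin{abstract}
Let $R(x)=\sum_{n\le x}\varphi(n)-3x^2/\pi^2$. We prove that the limiting distribution of $R(x)/x$ has tails of size $\exp(-\exp(\Theta(V^2)))$. This settles a problem of Lemke Oliver and Soundararajan, and refutes their expectation that $V$ should appear in place of $V^2$. The estimate is uniform enough to give $R(x)\ll_\eps x\sqrt{\log\log x}$ outside a subset of $[X,2X]$ of measure $O(X^{1/2+\eps})$. Apart from such a set, the extremal order of $R(x)$ is therefore the one in Montgomery's omega theorem, and is smaller than the order $x\log\log x$ that he conjectured. The main step is a sharp bound for truncated M\"obius sawtooth sums at every real argument, which rests on an inverse theorem for exponential sums with reciprocals.
\end{abstract}

\section{Introduction}\label{sec1}

Many error terms in number theory are superpositions of periodic functions. Such an error term often has a limiting distribution, and the tails of that distribution are the usual basis for predicting its maximal order. General background can be found in the books of \cite{MV} and \cite{Ten}. A well known instance of such a prediction is the work of \cite{GS} on the values of $L(1,\chi)$.

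One of the oldest examples is the error term
\[
R(x)=\sum_{n\le x}\varphi(n)-\frac{3}{\pi^2}x^2
\]
in the mean of Euler's function. \cite{Wal} proved that $R(x)\ll x(\log x)^{2/3}(\log\log x)^{4/3}$, and \cite{Liu} lowered the last exponent to $1/3$ [see also \cite{Suz}]. In the other direction, after work of \cite{PC} and \cite{ES51}, \cite{Mon} showed that
\[
R(x)=\Omega_\pm\big(x\sqrt{\log\log x}\big).
\]
He conjectured that the maximal order of $R(x)$ is $x\log\log x$.

The existence of a limiting distribution in this problem goes back to \cite{ES55}, but the size of its tails has remained unknown. Let $Z$ be a random variable with the limiting distribution of $R(x)/x$. \citet[Theorem 1.3]{LOS} proved that, for some $A>0$ and all large $v$,
\begin{equation}\label{old}
\p\big(Z>3e^\gamma v/\pi^2\big)\le\exp(-Ae^v/v).
\end{equation}
They observed that Montgomery's construction gives the much smaller lower bound $\exp(-e^{v^{2+\eps}})$. In line with his conjecture, they expected a lower bound like $\exp(-A'e^v\log v)$, which they established for two related sums. To our knowledge \eqref{old} has not been improved. Its proof does not use the signs of the M\"obius function. To use them one needs cancellation in sums of $\mu(d)e^{2\pi ix/d}$ when $x$ is arbitrarily large compared with $d$, where the methods of van der Corput and Vinogradov give nothing.

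Our aim is to show that the expected lower bound is false, and that
\begin{equation}\label{new}
\exp(-e^{CV^2})\le \p(Z>V)\le \exp(-e^{cV^2})
\end{equation}
for large $V$ and absolute constants $c,C>0$. Section \ref{sec2} expresses $R(x)/x$ as a sum of sawtooth functions and approximates it by the terms whose denominators have no prime factor above $y$. Section \ref{sec3} contains the main results. We give an inverse theorem for exponential sums with reciprocals, deduce that the truncated sum has maximum of exact order $\sqrt{\log y}$, and obtain a version of \eqref{new} on finite intervals. Section \ref{sec4} draws the consequences for the limiting distribution and for Montgomery's conjecture. We show that values of the conjectured size can occur only on a very sparse set, but we do not prove that this set is empty. The proofs are collected in the supplement at the end of the paper.

\section{Sawtooth representation of the error term}\label{sec2}

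Write $\psi(t)=t-\lfloor t\rfloor-1/2$ and $e(t)=e^{2\pi it}$. The letter $p$ always denotes a prime. The identity $\varphi(n)=\sum_{d\mid n}\mu(d)n/d$ gives
\[
\sum_{n\le x}\varphi(n)=\frac12\sum_{d\le x}\mu(d)\Big\{\Big(\frac xd-\psi\Big(\frac xd\Big)\Big)^2-\frac14\Big\},
\]
and hence
\begin{equation}\label{rep}
\frac{R(x)}x=-\sum_{d\le x}\frac{\mu(d)}d\,\psi\Big(\frac xd\Big)+O(1).
\end{equation}
The following example, which is the idea of \cite{Mon}, shows how many terms of this sum can be given the same sign.

\begin{example}\label{ex1}
Let $a$ be the product of the primes $p\le v$ with $p\equiv3\pmod 4$, and let $\chi_4$ be the non-principal character modulo $4$. For odd $k$ we have $\psi(k/4)=-\chi_4(k)/4$, and for $g\mid a$ we have $\mu(g)=\chi_4(g)$. Thus, if $b\in\{1,3\}$, $|\theta|\le1/8$ and $x=ab/4+\theta$, then
\begin{equation}\label{aligned}
\mu(g)\,\psi\Big(\frac xg\Big)=-\frac{\chi_4(ab)}4+\frac{\mu(g)\theta}{g}\qquad(g\mid a).
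\end{equation}
Only half of the primes take part, so $\sum_{g\mid a}1/g\asymp\sqrt{\log v}$.
\end{example}

The question is whether another choice of $x$ can do better. We study it for the following sums.

\begin{definition}\label{def1}
For $y\ge2$ let $\Pi(y)=\prod_{p\le y}p$, and let $\DD(y)$ be the set of positive divisors of $\Pi(y)$. For $x\in\R$ and $1\le u\le\infty$ put
\[
S(x;y,u)=\sum_{d\in\DD(y),\ d\le u}\frac{\mu(d)}d\,\psi\Big(\frac xd\Big),\qquad S(x;y)=S(x;y,\infty).
\]
\end{definition}

These sums have period $\Pi(y)$ in $x$, and they are trivially $O(\log y)$. Averaging over the primes that do not occur in Example \ref{ex1} gives a lower bound.

\begin{proposition}\label{prop1}
There is an absolute constant $c_0>0$ such that, for all large $v$, all $v\le y\le u\le\infty$ with $y$ finite, and each choice of sign,
\[
\meas\big\{x\in[0,\Pi(y)):\ \pm S(x;y,u)\ge c_0\sqrt{\log v}\big\}\ge\frac{e^{-v}}{\log y}\,\Pi(y).
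\]
\end{proposition}

The next result controls the terms of \eqref{rep} that $S(x;y)$ omits.

\begin{proposition}\label{prop2}
For $0<\eps\le1/20$ there is a constant $C_\eps$ such that, if $X\ge C_\eps$ and $C_\eps\le y\le(\log X)^{1/\eps}$, then
\[
\meas\Big\{x\in[X,2X]:\ \Big|\frac{R(x)}x+S(x;y)\Big|>C_\eps\Big\}\le X\exp(-y^\eps)+X^{1/2+4\eps}.
\]
\end{proposition}

Proposition \ref{prop2} reduces the upper bound in \eqref{new} to a deterministic problem, namely to finding the maximum of $|S(x;y)|$ over a full period.

\section{Main results}\label{sec3}

\subsection{An inverse theorem for sums with reciprocals}\label{sec31}

In Example \ref{ex1} the point $x$ is close to a fraction whose denominator is small and whose numerator has many prime factors. Our first result says that a large exponential sum forces this structure. It is convenient to state it in the language of probability. From now on $r=500$.

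\begin{definition}\label{def2}
Let $L\ge2$ and $L^{1000}\le U\le e^L$. A random variable is \emph{$L$-spread at scale $U$} if its values are primes in $(U,2U]$ and each value has probability at most $L^5/U$.
\end{definition}

\begin{theorem}\label{thm1}
Let $L$ be sufficiently large. Let $\bn,\bp,\bp_1,\dots,\bp_r$ be independent, have pairwise disjoint supports, and be $L$-spread at scales $N,P,P_1,\dots,P_r$, where
\begin{equation}\label{sep}
P\le P_i\quad\text{and}\quad L^{1/4}\log P_i\le\log N\qquad(1\le i\le r).
\end{equation}
Put $\bm=\bp_1\cdots\bp_r$ and $W=NPP_1\cdots P_r$. If a real number $z$ satisfies
\begin{equation}\label{large}
\Big|\E\,e\Big(\frac z{\bn\bp\bm}\Big)\Big|\ge\frac1L,
\end{equation}
then there is a reduced fraction $a/q$ with
\[
1\le q\le L^{20},\qquad |z-a/q|\le L^{40}W,\qquad \p(\bp\text{ divides }a)\ge L^{-2}.
\]
\end{theorem}

There is no restriction on the size of $z$. The proof uses the reciprocity relation for Kloosterman fractions [compare \cite{DFI}] and a count of congruences between sums of reciprocals in the manner of \cite{Kar}. These confine the integers $\lfloor z/n\rfloor$ to few residue classes modulo $p$. Counting congruent pairs, as in the larger sieve of \cite{Gal}, then produces the fraction $a/q$.

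\subsection{The maximum of the truncated sum and the frequency of large values}\label{sec32}

Theorem \ref{thm1} implies that Example \ref{ex1} is extremal up to a constant factor.

\begin{theorem}\label{thm2}
There is an absolute constant $C_1$ such that
\[
|S(x;y,u)|\le C_1\sqrt{\log y}
\]
for all $x\in\R$, $y\ge2$ and $1\le u\le\infty$. In particular, by Proposition \ref{prop1}, for large $y$ we have
\[
\sup_{x\in\R}\Big|\sum_{d\le y}\frac{\mu(d)}d\,\psi\Big(\frac xd\Big)\Big|\asymp\sqrt{\log y}.
\]
\end{theorem}

Together with Section \ref{sec2}, this determines how often $R(x)/x$ is large.

\begin{theorem}\label{thm3}
{\rm(i)} For every $\eps>0$ there is $c_\eps>0$ such that, for all $X\ge2$ and $V\ge1$,
\[
\meas\{x\in[X,2X]:|R(x)|>Vx\}\ll_\eps X\exp(-e^{c_\eps V^2})+X^{1/2+\eps}.
\]
{\rm(ii)} There is an absolute constant $C_2$ such that, for $V\ge C_2$, $X\ge\exp(e^{C_2V^2})$ and each choice of sign,
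\[
\meas\{x\in[X,2X]:\pm R(x)>Vx\}\ge X\exp(-e^{C_2V^2}).
\]
\end{theorem}

Part (ii) is a quantitative form of Montgomery's argument, and the main new assertion is part (i). The constants $C_1$ and $c_\eps$ are ineffective because we use the Siegel--Walfisz theorem.

\section{Some arithmetic applications}\label{sec4}

\subsection{The limiting distribution}\label{sec41}

If $x$ is uniformly distributed on $[1,X]$, then $R(x)/x$ converges in distribution as $X\to\infty$ \citep[Theorem 1.3]{LOS}. As in the introduction, let $Z$ denote the limit.

\begin{proposition}\label{prop3}
There are absolute constants $c,C>0$ such that, for all large $V$ and each choice of sign,
\[
\exp(-e^{CV^2})\le\p(\pm Z>V)\le\exp(-e^{cV^2}).
\]
Moreover $(\E|Z|^k)^{1/k}\asymp\sqrt{\log k}$ for $k\ge2$. The same statements hold for the limiting distribution, over integers $n$, of the function
\[
H(n)=\sum_{m\le n}\frac{\varphi(m)}m-\frac{6n}{\pi^2}
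\]
studied by \cite{ES55}.
\end{proposition}

\subsection{Montgomery's conjecture}\label{sec42}

Taking $V$ of order $\sqrt{\log\log X}$ in Theorem \ref{thm3} gives the following statement about extreme values.

\begin{proposition}\label{prop4}
For every $\eps>0$ there is $C_\eps$ such that, for large $X$,
\[
\meas\{x\in[X,2X]:|R(x)|>C_\eps x\sqrt{\log\log X}\}\ll_\eps X^{1/2+\eps}.
\]
There is an absolute constant $c>0$ such that, for large $X$ and each choice of sign,
\[
\meas\{x\in[X,2X]:\pm R(x)>cx\sqrt{\log\log X}\}\ge X\exp(-\sqrt{\log X}).
\]
\end{proposition}

Proposition \ref{prop4} does not disprove the conjecture that $R(x)=\Omega(x\log\log x)$, because it leaves an exceptional set. However, \eqref{rep} and Theorem \ref{thm2} give, for every $x$ and every $2\le y\le x$,
\[
\frac{R(x)}x=-\sum_{y<d\le x}\frac{\mu(d)}d\,\psi\Big(\frac xd\Big)+O(\sqrt{\log y}).
\]
(The case $y=x$ reads $R(x)\ll x\sqrt{\log x}$. We do not pursue pointwise bounds here.) The conjecture therefore requires the terms with $d>y$ to contribute $\Omega(\log\log x)$ whenever $\log y=o((\log\log x)^2)$. We expect instead that the maximal order of $R(x)$ is $x\sqrt{\log\log x}$.

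\newpage
\appendix
\centerline{\large\bf Supplement: Proofs}
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{lemma}{0}
\bigskip

We use Mertens' estimates, the prime number theorem, the Siegel--Walfisz theorem and the inequalities of Brun--Titchmarsh and P\'olya--Vinogradov in their standard forms [see \cite{MV}]. A bar denotes a multiplicative inverse modulo the denominator or modulus in question. The \emph{mass} of a set of positive integers is the sum of their reciprocals. We also need four known estimates.

First, the approximation of $\psi$ due to \cite{Vaa} implies that, for finitely many real numbers $w_d,t_d$ and any $H\ge1$,
\begin{equation}\label{vaaler}
\Big|\sum_dw_d\psi(t_d)\Big|\ll\frac1H\sum_d|w_d|+\sum_{1\le h\le H}\frac1h\Big(\Big|\sum_dw_de(ht_d)\Big|+\Big|\sum_d|w_d|e(ht_d)\Big|\Big).
\end{equation}
Second, if $F$ is multiplicative and $|F|\le2$ on prime powers, then
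\begin{equation}\label{HT}
\sum_{n\le v}|F(n)|\ll v\exp\Big(\sum_{p\le v}\frac{|F(p)|-1}p\Big)\qquad(v\ge1)
\end{equation}
\citep[Theorem III.3.5]{Ten}. Third, Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{d\in\DD(y),\ d>u}\frac1d\le u^{-1/\log y}\prod_{p\le y}\Big(1+\frac3p\Big)\ll u^{-1/\log y}(\log y)^3.
\end{equation}
Fourth, there is an absolute constant $B$ such that, for $f=1$ or $f=\mu$, any $A>0$, large $T$ and $\exp((\log T)^{7/10})\le M<M'\le2M$,
\begin{equation}\label{walfisz}
\sum_{M<d\le M'}f(d)\,e(T/d)\ll_A\big(M(\log T)^{-A}+M^{3/2}T^{-1/2}\big)(\log T)^B.
\end{equation}
This is the estimate behind the theorems of \cite{Wal} and \cite{Liu}; see \citet[Sections 3 and 4]{Suz} for this form. We use it only in Proposition \ref{prop2}.

\subsection*{Proofs for Section \ref{sec2}}

\begin{proof}[\bf Proof of Proposition \ref{prop1}]
Let $a$ and $x=ab/4+\theta$ be as in Example \ref{ex1}. We average $S(x+at;y,u)$ over the integers $0\le t<\Pi(y)/a$. Write $d\in\DD(y)$ as $d=fg$ with $g\mid a$ and $(f,a)=1$. Then $at/d$ is equidistributed on the multiples of $1/f$ modulo $1$. Since $\sum_{j=1}^f\psi(s+j/f)=\psi(fs)$, the average of $\psi((x+at)/d)$ is $\psi(x/g)/f$. By \eqref{aligned}, the average of $S(x+at;y,u)$ is
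\[
-\frac{\chi_4(ab)}4\sum_{f\mid\Pi(y)/a}\frac{\mu(f)}{f^2}\,G(u/f)+O(1),\qquad\text{where }G(s)=\sum_{g\mid a,\ g\le s}\frac1g.
\]
As $G$ is nondecreasing, the sum over $f$ is at least $(2-\zeta(2))G(u)\ge G(v)/3$.

Give the divisors $g$ of $a$ probabilities proportional to $1/g$. The mean of $\log g$ is then $\sum_{p\mid a}(\log p)/(p+1)=\frac12\log v+O(1)$. Markov's inequality shows that $G(v)\gg G(\infty)\gg\sqrt{\log v}$.

The points $ab/4+\theta+at$ form a set of measure $\Pi(y)/(4a)$ modulo $\Pi(y)$. For a suitable $b$ and a small $c_0$, the mean of $\pm S$ on this set is at least $2c_0\sqrt{\log v}$. Since $|S|\ll\log y$, we have $\pm S\ge c_0\sqrt{\log v}$ on a proportion $\gg1/\log y$ of the set. The result follows because $a=e^{(1/2+o(1))v}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop2}]
Put $D=\exp((\log X)^{3/4})$ and $D'=X/(\log X)^{2B+8}$, and let $x\in[X,2X]$. By \eqref{vaaler} with $H=(\log X)^2$, \eqref{walfisz} and partial summation, each dyadic range of $d$ in $(D,D']$ contributes $O((\log X)^{-2})$ to \eqref{rep}. On $[D',x]$ the function $s\mapsto\psi(x/s)/s$ has supremum and total variation at most $(\log X)^{O(1)}/X$. Since $\sum_{d\le s}\mu(d)\ll s\exp(-c\sqrt{\log s})$, this last range contributes $o(1)$. Thus the sum in \eqref{rep} may be restricted to $d\le D$. By \eqref{rankin}, so may the sum defining $S(x;y)$. Hence
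\[
\frac{R(x)}x+S(x;y)=-\sum_MG_M(x)+O(1),
\]
where $M$ runs over the numbers $y,2y,4y,\dots$ below $D$, and
\[
G_M(x)=\sum_{g\in\DD(y),\ g\le D}\frac{\mu(g)}g\sum_{\substack{M<m\le\min(2M,D/g)\\(m,\Pi(y))=1}}\frac{\mu(m)}m\,\psi\Big(\frac x{gm}\Big).
\]

Let $\|\cdot\|_{2k}$ be the $L^{2k}$ norm for the uniform distribution on $[X,2X]$, where $k$ is a positive integer with
\begin{equation}\label{kcond}
k\le y^{2\eps},\qquad D(2M)^{2k}\le X.
\end{equation}
Consider $F(x)=\sum_mb_mm^{-1}e(hx/(gm))$, where $h\ge1$, $g\le D$, $|b_m|\le1$, and $m$ runs over the squarefree integers in $(M,2M]$ coprime to $\Pi(y)$. Every nonzero frequency of $|F|^{2k}$ has absolute value at least $1/X$. Majorize the indicator of $[X,2X]$ by $3(\sin(\pi s)/(\pi s))^2$ with $s=x/X-3/2$. The Fourier transform of this majorant vanishes at those frequencies, so
\[
\|F\|_{2k}^{2k}\le3\sum\frac1{m_1\cdots m_{2k}},
\]
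summed over the solutions of $\sum_{i\le k}1/m_i=\sum_{i>k}1/m_i$. In a solution no prime divides exactly one $m_i$, a fact also used by \cite{LOS}. Since $1/m_i\le M^{-1/2+\eps}m_i^{-1/2-\eps}$, we get
\begin{align*}
\|F\|_{2k}^{2k}&\le3M^{-k(1-2\eps)}\prod_{p>y}\Big(1+\sum_{j\ge2}\binom{2k}jp^{-j(1/2+\eps)}\Big)\\
&\le3M^{-k(1-2\eps)}\exp\Big(4k^2\sum_{p>y}p^{-1-2\eps}\Big)\le M^{-k(1-2\eps)}e^{O_\eps(k)}.
\end{align*}
By \eqref{vaaler} with $H=M$ and Minkowski's inequality, $\|G_M\|_{2k}\ll_\eps M^{-1/2+\eps}(\log M)^2$. This is at most $M^{-1/2+2\eps}$ once $y$ is large. Hence $|G_M(x)|\le M^{-\eps}$ outside a proportion $M^{-(1-6\eps)k}$ of $[X,2X]$.

For each $M$ take the largest $k$ satisfying \eqref{kcond}. The exceptional proportions for those $M$ with $k=\lfloor y^{2\eps}\rfloor$ add up to at most $\exp(-y^\eps)$. For the other $M$ we have $(2M)^k\ge X^{1/2-o(1)}$ and $M^{1-6\eps}\ge(2M)^{1-7\eps}$, so their proportions add up to at most $X^{-1/2+4\eps}$. Outside these sets, $\sum_M|G_M(x)|\le\sum_MM^{-\eps}\ll_\eps1$.
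\end{proof}

\subsection*{Proofs for Section \ref{sec3}}

In the next three lemmas we keep the notation of Theorem \ref{thm1}, and $L$ is sufficiently large. Inside a probability, a vertical bar denotes divisibility. If $\mathbf v$ is $L$-spread at scale $U$, then
\begin{align}
\p(\mathbf v\equiv b \bmod g)&\le L^5(1/g+1/U)&&\text{for all $b$ and $g\ge1$},\label{s1}\\
\p(\mathbf v\mid s)&\le L^6/U&&\text{for integers }0<|s|\le e^{5L}.\label{s2}
\end{align}
The second bound holds because $s$ has at most $L$ prime factors above $U$.

We replace $\bm$ by a large sample whose members have a small common multiple. Put $k=\lceil L^{1/5}\rceil$ and $K=k^r\ge L^{100}$. For each $i\le r$ take copies $\bp_{i,1},\dots,\bp_{i,k}$ of $\bp_i$, independent of each other and of all other variables. Call this array the \emph{sample}, and let $\Lambda$ be the product of its entries. By \eqref{sep}, $\log\Lambda\le2rkL^{-1/4}\log N$. Therefore
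\begin{equation}\label{small}
\Lambda\le N^{1/100},\quad\text{and likewise}\quad P\le\bm\le N^{1/100}.
\end{equation}
For $\nu\in\{1,\dots,k\}^r$ put $m_\nu=\prod_i\bp_{i,\nu_i}$. Each $m_\nu$ divides $\Lambda$ and has the distribution of $\bm$. For an integer $t$ and a value $p$ of $\bp$ define
\[
T(t,p)=\frac1K\sum_\nu e\Big(\frac t{pm_\nu}\Big).
\]
Call $p$ \emph{regular} for the sample if, in each residue class modulo $\Lambda$, the integers $t$ with $|T(t,p)|\ge L^{-2}$ occupy at most $P^{1/10}$ classes modulo $p$.

\begin{lemma}\label{lem1}
Each value $p$ of $\bp$ is regular with probability at least $1-L^{-2}$.
\end{lemma}

\begin{proof}
Let $j=\lceil\log(2P)/(99\log L)\rceil$, so that $j\le L<p$. Let $J$ be $pK^{-2j}$ times the number of tuples $(\nu^1,\dots,\nu^{2j})$ with
\begin{equation}\label{cong}
\sum_{l\le j}\overline{m_{\nu^l}}-\sum_{l>j}\overline{m_{\nu^l}}\equiv0\pmod p.
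\end{equation}
In at most $j!K^j$ tuples the last $j$ indices are a permutation of the first $j$. For any other tuple, the left side of \eqref{cong} is a nonzero polynomial of degree $r$ over $\mathbb F_p$ in the inverses of the entries of the sample. These inverses are independent, and by \eqref{s1} each takes any given value with probability at most $2L^5/P$. The induction on the number of variables that proves the Schwartz--Zippel lemma \citep{Sch} bounds the probability of vanishing by the degree times the largest atom. Hence
\[
\E J\le2P\big((j/K)^j+2rL^5/P\big)\le1+4rL^5,
\]
because $(j/K)^j\le L^{-99j}\le1/(2P)$. So $J\le L^8$ with probability at least $1-L^{-2}$.

If $t\equiv b\pmod\Lambda$, the relation $1/(pm)\equiv\overline m/p+\overline p/m\pmod1$ gives
\[
T(t,p)=\frac1K\sum_\nu e(b\overline p/m_\nu)\,e(t\overline{m_\nu}/p).
\]
For every $b$, orthogonality shows that the $2j$-th powers of the absolute value of the right side, summed over $t$ modulo $p$, total at most $J$. When $J\le L^8$, the number of classes with $|T(t,p)|\ge L^{-2}$ is thus at most $L^{8+4j}\le L^{12}(2P)^{4/99}\le P^{1/10}$.
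\end{proof}

Let $\FF$ be the set of reduced fractions $a/q$ with
\[
1\le q\le N,\qquad|z-a/q|\le N^{11/10},\qquad\p(\bp\mid a)\ge P^{-1/5}.
\]
Two distinct members satisfy $0<|aq'-a'q|\le2N^{31/10}$. Hence, by \eqref{s2},
\begin{equation}\label{overlap}
\p(\bp\text{ divides $a$ and $a'$})\le L^6/P,\qquad \p(\bn\text{ divides $a$ and $a'$})\le L^6/P.
\end{equation}
It follows that $|\FF|\le2P^{1/5}$, since otherwise the union of $\lceil2P^{1/5}\rceil$ of the events $\{\bp\mid a\}$ would have probability at least $2-O(L^6P^{-3/5})>1$. Let $\FF_0$ consist of the members of $\FF$ with $q\le N^{1/10}$. Let $\Gamma$ be the set of values $(n,p)$ of $(\bn,\bp)$ such that $np\mid a$ for some $a/q\in\FF_0$. These sets do not depend on the sample.

\begin{lemma}\label{lem2}
We have $\big|\E\big[\one_{(\bn,\bp)\notin\Gamma}\,e(z/(\bn\bp\bm))\big]\big|\le4L^{-2}$.
\end{lemma}

\begin{proof}
Put $z_n=\lfloor z/n\rfloor$. The expectation equals $\E[\one_{(\bn,\bp)\notin\Gamma}T(z_\bn,\bp)]+O(1/P)$, where we also average over the sample. Fix the sample, and let $\mathcal B$ be the set of $(n,p)\notin\Gamma$ such that $p$ is regular and $|T(z_n,p)|\ge L^{-2}$. By Lemma \ref{lem1} it suffices to prove that $\beta=\p((\bn,\bp)\in\mathcal B)$ is at most $L^{-2}$.

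Draw a residue $b$ modulo $\Lambda$ with the distribution of $z_\bn$. Then draw $\bn$ and $\bn'$ independently from the distribution of $\bn$ conditioned on $z_\bn\equiv b$. Let $\bp$ be independent of these choices, and consider the event
\[
\mathcal E=\big\{(\bn,\bp)\in\mathcal B,\ (\bn',\bp)\in\mathcal B,\ z_\bn\equiv z_{\bn'}\bmod\bp\big\}.
\]
Given $b$ and $p$, the integers $z_n$ with $(n,p)\in\mathcal B$ lie in at most $P^{1/10}$ classes modulo $p$. Applying the Cauchy--Schwarz inequality over these classes, and then over $(b,p)$, gives
\begin{equation}\label{lowE}
\p(\mathcal E)\ge P^{-1/10}\beta^2.
\end{equation}

To bound $\p(\mathcal E)$ from above, call $(n,n')$ \emph{degenerate} if $|n'-n|\le4N^{9/10}$, or if $n'-n$ is divisible by the denominator of a member of $\FF\setminus\FF_0$. For each $n$ there are at most $3P^{1/5}N^{9/10}$ such $n'$. If the residue $b$ has probability $\pi_b$, a pair belonging to $b$ has probability at most $\p(\bn=n)\pi_b^{-1}L^5/N$. Summing over $n'$, $n$ and $b$ and using \eqref{small}, we see that $(\bn,\bn')$ is degenerate with probability at most $3\Lambda L^5P^{1/5}N^{-1/10}\le1/P$.

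Now fix a nondegenerate pair, and write in lowest terms
\[
\frac aq=\frac{nn'(z_n-z_{n'})}{n'-n}.
\]
Then $q$ divides $n'-n$. The prime $n$ divides $a$, because $0<|n'-n|<n$. Moreover,
\[
\Big|z-\frac aq\Big|=\frac{|n'(z-nz_n)-n(z-n'z_{n'})|}{|n'-n|}\le\frac{4N^2}{|n'-n|}\le N^{11/10}.
\]
By \eqref{s2}, $\bp$ divides $n'-n$ with probability at most $L^6/P$. If it does not and $\mathcal E$ occurs, then $\bp\mid a$. In that case $a/q\notin\FF_0$, since $(n,\bp)\notin\Gamma$. Also $a/q\notin\FF\setminus\FF_0$, since the pair is nondegenerate. So $a/q\notin\FF$, which forces $\p(\bp\mid a)<P^{-1/5}$. Altogether,
\[
\p(\mathcal E)\le1/P+L^6/P+P^{-1/5}\le2P^{-1/5}.
\]
With \eqref{lowE} this gives $\beta^2\le2P^{-1/10}\le L^{-4}$.
\end{proof}

\begin{lemma}\label{lem3}
If $a/q\in\FF_0$ and $\big|\E\big[\one_{\bn\bp\mid a}\,e(z/(\bn\bp\bm))\big]\big|\ge L^{-4}$, then $q\le L^{20}$ and $|z-a/q|\le L^{40}W$.
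\end{lemma}

\begin{proof}
Fix a value $m$ of $\bm$ for which the inequality still holds. Put $g=qm\le N^{1/9}$ and $\theta=z-a/q$. If $np\mid a$, then $np$ is coprime to $g$ and
\[
\frac z{npm}\equiv\frac{a\,\overline{np}}g+\frac\theta{npm}\pmod1.
\]
Apply the Cauchy--Schwarz inequality in $\bn$, and extend the resulting sum to all integers $n\in(N,2N]$ coprime to $g$. With an independent copy $\bp'$ of $\bp$, this gives
\begin{equation}\label{CS}
L^{-13}\le\E\big[\one_{\bp\mid a}\one_{\bp'\mid a}\,|Y(\bp,\bp')|\big],
\end{equation}
where
\[
Y(p,p')=\frac1N\sum_{\substack{N<n\le2N\\(n,g)=1}}e\Big(\frac{a(\overline p-\overline{p'})\overline n}g+\frac\lambda n\Big),\qquad\lambda=\frac\theta m\Big(\frac1p-\frac1{p'}\Big).
\]
Since $|\lambda|\le N^{11/10}$, the sum of $e(\lambda/n)$ over one class modulo $g$ equals $g^{-1}\int_N^{2N}e(\lambda/s)\,ds+O(N^{1/10})$. The integral is $\ll N\min(1,N/|\lambda|)$. Summation over the reduced classes produces a Ramanujan sum, whose absolute value is at most $(g,a(p-p'))\le m\,(q,p-p')$. Therefore
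\begin{equation}\label{Ybound}
Y(p,p')\ll\frac{(q,p-p')}q\min\Big(1,\frac N{|\lambda|}\Big)+N^{-1/2}.
\end{equation}

If $p\ne p'$, then $(q,p-p')$ is a divisor of $q$ not exceeding $P$. So \eqref{s1} gives $\E(q,\bp-\bp')/q\le L^5/P+2L^5\tau(q)/q$, where $\tau$ is the divisor function. By \eqref{CS} and \eqref{Ybound}, $q/\tau(q)\ll L^{18}$, and hence $q\le L^{20}$.

Next, $|\bp-\bp'|\le PL^{-19}$ has probability $O(L^{-14})$. Outside this event, $|\lambda|\ge|\theta|/(4L^{19}mP)$. Now \eqref{CS} and \eqref{Ybound} give $|\theta|\ll L^{32}NPm\ll L^{32}W$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Summed over all pairs of members of $\FF_0$, each probability in \eqref{overlap} totals at most $P^{-1/2}$. Bonferroni's inequality therefore gives
\[
\sum_{a/q\in\FF_0}\p(\bp\mid a)\le2,\qquad\sum_{a/q\in\FF_0}\p(\bn\mid a)\le2,
\]
and shows that $\one_{(\bn,\bp)\in\Gamma}$ differs from $\sum_{a/q\in\FF_0}\one_{\bn\bp\mid a}$ by at most $P^{-1/2}$ in mean. By \eqref{large} and Lemma \ref{lem2},
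\[
\sum_{a/q\in\FF_0}\big|\E\big[\one_{\bn\bp\mid a}\,e(z/(\bn\bp\bm))\big]\big|\ge\frac1{2L}.
\]
Each term is at most $\p(\bn\mid a)\,\p(\bp\mid a)$. So the fractions with $\p(\bp\mid a)<L^{-2}$ contribute at most $2L^{-2}$. There are at most $2L^2$ others, and one of them must contribute at least $L^{-4}$. Lemma \ref{lem3} applies to this fraction.
\end{proof}

The next two lemmas treat the structured case. For a set $\PP$ of primes, let $\langle\PP\rangle$ be the set of squarefree integers all of whose prime factors lie in $\PP$. The first lemma, proved by the familiar device of convolving with $1$, is the origin of the exponent $1/2$.

\begin{lemma}\label{lem4}
Let $Y\ge2$, let $\PP$ be a set of primes not exceeding $Y$, and let $I$ be an interval. Then $\sum_{g\in\langle\PP\rangle\cap I}\mu(g)/g\ll1$, and for every non-principal character $\chi$ modulo $q$,
\[
\sum_{g\in\langle\PP\rangle\cap I}\frac{\mu(g)\chi(g)}g\ll q^{1/20}\sqrt{\log Y}.
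\]
\end{lemma}

\begin{proof}
It suffices to treat $I=[1,v]$. Let $\chi$ be any character, let $f=\mu\chi\one_{\langle\PP\rangle}$, and let $F=1*f$. Then $\sum_{n\le v}F(n)=v\sum_{g\le v}f(g)/g+O(v)$. For $j\ge1$, $F(p^j)$ equals $1-\chi(p)$ if $p\in\PP$ and equals $1$ otherwise. Since $s-1\le s^2/4$ for real $s$,
\[
|1-\chi(p)|-1\le\tfrac14|1-\chi(p)|^2\le\tfrac12\big(1-\operatorname{Re}\chi(p)\big).
\]
The right side is nonnegative, so \eqref{HT} yields
\[
\sum_{g\le v}\frac{f(g)}g\ll\exp\Big(\frac12\sum_{p\le Y}\frac{1-\operatorname{Re}\chi(p)}p\Big).
\]
Taking $\chi=1$ proves the first claim. For non-principal $\chi$ we have $|\sum_{p\le Y}\chi(p)/p|\le\frac1{10}\log q+O(1)$. This follows from the trivial bound for $p\le\exp(q^{1/10})$ and the Siegel--Walfisz theorem for larger $p$, and it proves the second claim.
\end{proof}

From now on $y$ is large, and
\[
L=\log y,\qquad Q=L^{21},\qquad w=L^{1000}.
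\]

\begin{lemma}\label{lem5}
Let $2\le q\le Q$ and $(a,q)=1$. Let $\PP$ be a set of primes $p\le y$ not dividing $q$, and let $I$ be an interval. Then
\[
\sum_{g\in\langle\PP\rangle\cap I}\frac{\mu(g)}g\,\psi\Big(\frac{a\overline g}q\Big)\ll q^{-1/4}\sqrt L+(\log L)^2.
\]
\end{lemma}

\begin{proof}
Put $\PP_i=\PP\cap(2^i,2^{i+1}]$. We retain the integers
\[
g=p_1p_2m,\qquad p_1\in\PP_i,\quad p_2\in\PP_j,\quad i>j,\quad 2^j\ge Q^2,\quad m\in\langle\PP\cap[2,2^j]\rangle.
\]
This representation is unique. Any other $g\in\langle\PP\rangle$ either has at most one prime factor above $2Q^2$, or has two prime factors in some $\PP_j$ and at most one above $2^{j+1}$. These integers have mass
\[
\ll\log L\Big(\log Q+\sum_{1\le j\le2L}j^{-2}\cdot j\Big)\ll(\log L)^2.
\]
For the retained integers we replace the condition $g\in I$ by $2^{i+j}m\in I$. This affects only integers within a factor $4$ of an endpoint of $I$, which have mass $O(1)$.

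For $(g,q)=1$ we have $\psi(a\overline g/q)=\sum_\chi\alpha_\chi\chi(g)$, summed over the characters modulo $q$, where
\[
|\alpha_\chi|=\frac1{\varphi(q)}\Big|\sum_{b=1}^{q}\chi(b)\psi(b/q)\Big|.
\]
The principal coefficient vanishes by the symmetry $b\mapsto q-b$. The others are $O(q^{-2/5})$ by the P\'olya--Vinogradov inequality and partial summation. Put $A_i(\chi)=\sum_{p\in\PP_i}\chi(p)/p$. For $2^i\ge Q^2$, orthogonality and the Brun--Titchmarsh inequality give $\sum_\chi|A_i(\chi)|^2\ll i^{-2}$. We bound the sum over $m$ by Lemma \ref{lem4} with $Y=2^j$. The retained integers then contribute
\[
\ll q^{-2/5+1/20}\sum_{i,j}\sqrt j\sum_\chi|A_i(\chi)A_j(\chi)|\ll q^{-1/4}\sum_{1\le j<i\le2L}\frac1{i\sqrt j}\ll q^{-1/4}\sqrt L.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
The bound is trivial for bounded $y$, and by \eqref{rankin} we may assume that $u\le e^{L^2}$. Fix $x$. Write $\den(\rho)$ for the reduced denominator of a rational number $\rho$.

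\medskip\noindent\emph{Step 1: the rational points attached to $x$.}
For a reduced fraction $\rho=a/q$, let $\PP(\rho)$ be the set of primes in $(w,y]$ dividing $a$, and let $s(\rho)$ be its mass. Call $\rho$ a \emph{centre} if
\[
q\le Q,\qquad|x-\rho|\le e^{2L^2},\qquad s(\rho)\ge L^{-8}.
\]
Two distinct centres satisfy $0<|aq'-a'q|\le2Q^2e^{2L^2}$. So $\PP(\rho)\cap\PP(\rho')$ has at most $L^2$ elements, and mass at most $L^2/w$. The primes up to $y$ have mass $\log L+O(1)$. By Bonferroni's inequality there are therefore at most $L^9$ centres, and
\begin{equation}\label{sums}
\sum_\rho s(\rho)\le\log L+O(1).
\end{equation}
Call a centre \emph{heavy} if $s(\rho)\ge\frac25\log L$, and \emph{light} otherwise. There are at most two heavy centres.

Discard the primes that lie in $\PP(\rho)$ for more than one centre. Their mass is at most $L^{20}/w$. Give each remaining prime in $(w,y]$ the colour $\rho$ if it lies in $\PP(\rho)$ for a heavy centre $\rho$, and a neutral colour otherwise.

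\medskip\noindent\emph{Step 2: decomposition into boxes.}
Cover $(w,y]$ by $O(L^3)$ consecutive intervals $(U,(1+L^{-2})U]$, starting at $w$. A \emph{cell} is the set of primes of one colour in one interval, and $U$ is its scale. Discard the cells of mass less than $L^{-5}$, whose total mass is $O(L^{-2})$. A prime chosen from a remaining cell with probability proportional to $1/p$ is $L$-spread at the scale of that cell.

Write $d\in\DD(y)$ as $d=d_0p_1\cdots p_\ell$ with $d_0\in\DD(w)$ and $w<p_1<\dots<p_\ell$. Call $d$ \emph{standard} if the $p_i$ lie in remaining cells with distinct scales $U_1<\dots<U_\ell$, and
\begin{equation}\label{standard}
\ell\ge r+6,\qquad\log U_{\ell-2}\ge L^{1/4}\log U_{r+3}.
\end{equation}
The integers with a discarded prime, or with two primes in one interval, have mass $\ll L\cdot L^{-2}\log L$. Those with $\ell<r+6$ have mass $\ll(\log L)^{r+6}$. If the second condition in \eqref{standard} fails, then $p_{r+4},\dots,p_{\ell-2}$ lie between $p_{r+3}$ and $2p_{r+3}^{L^{1/4}}$. By Mertens' estimate, summing over these primes costs a factor $O(L^{1/4})$. Summing over $d_0$ and the other $r+5$ primes costs $O((\log L)^{r+6})$. Thus the nonstandard integers have mass
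\begin{equation}\label{nonst}
\ll L^{1/4}(\log L)^{r+6}.
\end{equation}

A \emph{box} is the set of all standard integers with given $d_0$ and given cells. The function $\mu$ is constant on a box. If a box meets $[1,u]$, then $\ell\le L^2/\log w$, so its elements differ by a factor of at most $(1+L^{-2})^\ell\le2$.

For a heavy centre $\rho$ put
\[
\mathcal M_\rho=\big\{d\in\DD(y):\ L^{-40}|x-\rho|\le d\le u,\ \den(\rho/d)\le Q\big\},
\]
and let $S_\rho$ be the part of $S(x;y,u)$ with $d\in\mathcal M_\rho$. Since $w>Q$, a standard $d$ satisfies $\den(\rho/d)\le Q$ exactly when all its cells have colour $\rho$ and $\den(\rho/d_0)\le Q$. This condition depends only on the box. The boxes that meet $[1,u]$ and straddle $u$ or one of the thresholds $L^{-40}|x-\rho|$ have total mass $O(1)$. Every other box meeting $[1,u]$ lies in $[1,u]$, and it either lies in exactly one $\mathcal M_\rho$ or meets none. In the last case we call it \emph{minor}. In view of \eqref{nonst}, it remains to bound the contribution of the minor boxes and each $S_\rho$ by $O(\sqrt L)$.

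\medskip\noindent\emph{Step 3: minor boxes.}
In each minor box reserve two cells, choosing them of different colours if possible. From the unreserved cells select $r+1$ among the lowest $r+3$, and one among the highest three. Let $\bp,\bp_1,\dots,\bp_r,\bn$ be independent random primes from the selected cells, in increasing order of scale, with probabilities proportional to their reciprocals. By \eqref{standard} they satisfy the hypotheses of Theorem \ref{thm1}.

Fixing the primes in all unselected cells splits the box into \emph{fibres}, on which $d=d'\bn\bp\bm$ with $d'$ fixed. The contribution of a fibre has absolute value equal to its mass times $|\E\psi(x/(d'\bn\bp\bm))|$. Call the fibre \emph{exceptional} if \eqref{large} holds with $z=hx/d'$ for some integer $1\le h\le L$. By \eqref{vaaler} with $H=L$, the expectation is $O(L^{-1}\log L)$ on all other fibres. Since $\DD(y)$ has mass $O(L)$, these fibres contribute $O(\log L)$ in total.

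For an exceptional fibre, let $a'/q'$ be the fraction supplied by Theorem \ref{thm1}, and put $\rho=a'd'/(hq')$. For every $d$ in the fibre,
\begin{equation}\label{attached}
\den(\rho)\le\den(\rho/d')\le hq'\le Q,\qquad|x-\rho|\le L^{40}Wd'\le L^{40}d.
\end{equation}
Every prime in $(w,y]$ dividing $a'd'$ belongs to $\PP(\rho)$. At least $P/L^7$ values of $\bp$ divide $a'$, so $s(\rho)\ge L^{-8}$. Thus $\rho$ is a centre.

We claim that $\rho$ is light. If it were heavy, both reserved cells would have colour $\rho$, because each contains a prime factor of $d'$. By the choice of the reserved cells, all cells of the box would have colour $\rho$. Then $\den(\rho/d)=\den(\rho/d')$, and \eqref{attached} would give $d\in\mathcal M_\rho$. This is impossible in a minor box.

So every integer in an exceptional fibre is a product of an element of $\DD(w)$, of $r+2$ primes up to $y$, and of an element of $\langle\PP(\rho)\rangle\setminus\{1\}$ for some light centre $\rho$. By \eqref{sums} and the inequality $e^s-1\le se^s$, these integers have mass
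\[
\ll(\log L)^{r+3}\sum_{\rho\text{ light}}\big(e^{s(\rho)}-1\big)\ll L^{2/5}(\log L)^{r+4}\ll\sqrt L.
\]

\medskip\noindent\emph{Step 4: heavy centres.}
Let $\rho=a/q$ be heavy and put $\theta=x-\rho$. The elements of $\mathcal M_\rho$ with $d\le2Q|\theta|$ have mass $O(\log L)$. Write each of the others as $d=fg$ with $g=(d,a)$. Then $(f,a)=1$ and $\den(\rho/d)=qf$. So $f$ runs over the squarefree integers up to $Q/q$ that are coprime to $a$. For given $f$, the integer $g$ runs over the elements of $\langle\PP\rangle$ in an interval, where $\PP=\{p\le y:p\mid a\}$. We have
\[
\frac xd\equiv\frac{a\overline g}{qf}+\frac\theta d\pmod1,\qquad\Big|\frac\theta d\Big|<\frac1{2Q}.
\]
If $qf\ge2$, it follows that $\psi(x/d)=\psi(a\overline g/(qf))+\theta/d$. If $qf=1$, then $\psi(x/d)=\pm1/2+\theta/d$, with a sign depending only on $\theta$. The terms $\theta/d$ contribute at most $|\theta|\sum_{d>2Q|\theta|}d^{-2}\ll1$. Apply Lemma \ref{lem5} with modulus $qf$ when $qf\ge2$, and the first claim of Lemma \ref{lem4} when $qf=1$. This gives
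\[
S_\rho\ll\log L+\sum_{f\le Q}\frac1f\big(f^{-1/4}\sqrt L+(\log L)^2\big)\ll\sqrt L.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
(i) We may assume that $\eps\le1/5$ and that $V$ and $X$ are large in terms of $\eps$. Put
\[
y=\min\big\{\exp(V^2/(4C_1^2)),\ (\log X)^{4/\eps}\big\}.
\]
By Theorem \ref{thm2}, $|S(x;y)|\le V/2$ for every $x$. Proposition \ref{prop2}, with $\eps/4$ in place of $\eps$, shows that $|R(x)|\le Vx$ outside a set of measure at most $X\exp(-y^{\eps/4})+X^{1/2+\eps}$. The first term equals either $1$ or $X\exp(-e^{c_\eps V^2})$ with $c_\eps=\eps/(16C_1^2)$.

(ii) Put $v=\exp(4V^2/c_0^2)$ and $y=v^{40}$. If $C_2$ is large enough, then $X\ge e^{2y}\ge\Pi(y)$, so complete periods of $S(\cdot\,;y)$ cover at least half of $[X,2X]$. By Proposition \ref{prop1}, $\mp S(x;y)\ge2V$ on a subset of measure at least $Xe^{-v}/(2\log y)$. Proposition \ref{prop2} with $\eps=1/20$ excludes a set of measure at most $Xe^{-v^2}+X^{7/10}\le2Xe^{-v^2}$. On what remains we have $\pm R(x)>Vx$, and its measure is at least $Xe^{-2v}\ge X\exp(-e^{C_2V^2})$.
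\end{proof}

\subsection*{Proofs for Section \ref{sec4}}

\begin{proof}[\bf Proof of Proposition \ref{prop3}]
Convergence in distribution on $[1,X]$ implies convergence on $[X,2X]$ to the same limit. Let $X\to\infty$ in Theorem \ref{thm3}, using part (i) with $\eps=1/5$ and part (ii) at level $V+1$. The portmanteau theorem gives the tail bounds, after adjusting the constants.

For large $k$, the lower tail bound at $V=\sqrt{(\log k)/C}$ gives $\E|Z|^k\ge e^{-k}V^k$. For the upper bound put $V_0=\sqrt{(2\log k)/c}$. If $V\ge V_0$, then $e^{cV^2}\ge ke^{cV^2/2}\ge2kV$. Hence
\[
\E|Z|^k\le V_0^k+2\int_0^\infty kV^{k-1}e^{-2kV}\,dV\le V_0^k+2.
\]
Finally, the identity $\varphi(m)/m=\sum_{d\mid m}\mu(d)/d$, the bound $\sum_{d\le x}\mu(d)/d\ll1$ and \eqref{rep} give $H(n)=R(x)/x+O(1)$ for $n\le x<n+1$. A bounded perturbation affects only the constants in the tail bounds, so the same conclusions hold for $H$.
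\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop4}]
Take $V^2=(\log\log X)/c_\eps$ in Theorem \ref{thm3}(i), and $V^2=(\log\log X)/(2C_2)$ in Theorem \ref{thm3}(ii).
\end{proof}

\end{document}
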